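\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\Le}{\mathcal{L}}
\DeclareMathOperator{\diam}{diam}

\title{Unit Hausdorff density in non-integer dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every real $\alpha\ge 6$ we construct a metric space in which each ball of radius $r$ has $\alpha$-dimensional Hausdorff measure exactly $(2r)^\alpha$. Hence, in metric spaces, Hausdorff density one does not force the dimension to be an integer. The examples are closed subsets of Carnot groups of step two, for a left-invariant distance built from a self-similar $\frac12$-H\"older function.
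\end{abstract}
\maketitle

By the work of A.~S.~Besicovitch, J.~M.~Marstrand and P.~Mattila~\cite{Besicovitch,Marstrand61,Marstrand64,Mattila75}, a subset of Euclidean space whose Hausdorff measure has density one almost everywhere is rigid in two ways: its dimension is an integer, and it is rectifiable. Both conclusions were conjectured to hold in every metric space, see~\cite{JuliaMerlo}. D.~Bate~\cite{Bate} recently disproved the second one by an example of dimension $2$. In this paper we disprove the first: every real number $\alpha\geq6$ is the dimension of a metric space with Hausdorff density one at all points.

\medskip

Let $(X,d)$ be a metric space and let $B(p,r)$ denote its closed balls. For $\alpha>0$ we normalize the Hausdorff measure as
\[
\Ha^\alpha(E)=\sup_{\delta>0}\ \inf\Big\{\sum_{j}(\diam A_j)^\alpha:\ E\subset\bigcup_{j=1}^\infty A_j,\ \diam A_j\le\delta\Big\}.
\]
A Borel set $E\subset X$ with $0<\Ha^\alpha(E)<\infty$ has \emph{unit density} in dimension $\alpha$ if
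\begin{equation}\label{eq:unit}
\lim_{r\to0}\frac{\Ha^\alpha(E\cap B(p,r))}{(2r)^\alpha}=1\qquad\text{for $\Ha^\alpha$-almost every $p\in E$.}
\end{equation}
The value of the limit is essential. Its mere existence says nothing about integrality, since on the snowflake $(\R,|\cdot|^{1/\alpha})$, $\alpha>1$, it exists and equals $2^{1-\alpha}$. The value $1$ is the largest possible. It requires small balls to be almost \emph{isodiametric}, i.e., $B(p,r)$ must have almost maximal measure among the nearby sets of diameter at most $2r$.

\medskip

B.~Kirchheim~\cite{Kirchheim} proved that~\eqref{eq:unit} holds for rectifiable sets in any metric space, and D.~Preiss and J.~Ti\v ser~\cite{PreissTiser} proved the converse for $\alpha=1$; we refer to~\cite{MattilaSurvey} for the history of the problem. S.~Rigot~\cite{Rigot} showed that balls in non-Abelian Carnot groups fail to be isodiametric for several natural distances. A.~Julia and A.~Merlo~\cite{JuliaMerlo} proved that, in every homogeneous group with a suitable ``smooth-box'' distance, \eqref{eq:unit} implies that $\alpha$ is an integer and $E$ is rectifiable. On the negative side, the space of~\cite{Bate} is purely $2$-unrectifiable and satisfies $\Ha^2(B(p,r))=(2r)^2$ for all $p$ and $r$. To our knowledge, no set with unit density was known for any non-integer $\alpha$.

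The embedding of our examples in Carnot groups adapts the idea used by A.~Julia, S.~Nicolussi Golo and D.~Vittone~\cite{JNGV} to produce nowhere differentiable intrinsic Lipschitz graphs: a self-similar $\frac12$-H\"older function of a second-layer variable is coupled with a commuting horizontal direction. We write $\HH$ for the first Heisenberg group and $\delta_w$ for the dilations of a Carnot group. The result is the following.

\begin{Theorem}\label{thm:main}
For every real $\alpha\ge6$ there is a proper metric space $(X,d)$, with transitive isometry group, such that
\begin{itemize}
\item[(a)] $\Ha^\alpha(B(p,r))=(2r)^\alpha$ for all $p\in X$ and $r>0$,
\item[(b)] $\Ha^\alpha(A)\le(\diam A)^\alpha$ for all $A\subset X$.
\end{itemize}
In particular, the open balls of $X$ have unit density in dimension $\alpha$.

Moreover, $X$ is isometric to a closed subset of a Carnot group $\G=\HH\times\dots\times\HH\times\R^4$, endowed with a left-invariant distance $d_\G$ that is bi-Lipschitz equivalent to the Carnot--Carath\'eodory distance and satisfies $d_\G(\delta_wp,\delta_wp')=w\,d_\G(p,p')$ for some $w>1$.
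\end{Theorem}

Before proving the theorem we discuss its ingredients and its scope.

\begin{Remark}
The link with~\cite{JNGV} is already visible in $\HH\times\R$. Let $t$ be the coordinate on the center of $\HH$ and $s$ the one on $\R$. The simplest example in~\cite{JNGV} is the graph $s=u(t)$ of a $\frac12$-H\"older function whose difference quotients do not tend to zero at any point. We insert a function of this kind into the distance. On the $(t,s)$-plane the distance from the origin will be $|s|+u(t)$, so that spheres lie on the graphs $s=\pm(r-u(t))$.

The triangle inequality requires $u$ to be subadditive, so we need a different function from the one in~\cite{JNGV}; it is constructed in the Appendix. At every point $t$ of the Cantor set $K$ of the sums $\sum_i y_iw^{2i}$, $y_i\in\{0,1\}$, changing any one digit produces a point $t'$ with $|u(t')-u(t)|=|t'-t|^{1/2}$. Moreover,
\[
u(t-t')=u(t)+u(t')\qquad\text{if $t,t'\in K$ have no digit $1$ in the same position.}
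\]
For the homogeneous function $|t|^{1/2}$ this equality only holds when $tt'=0$. The abundance of such equalities is what makes our balls isodiametric.
\end{Remark}

\begin{Remark}
As an abstract space, $X$ is a product $\R^3\times\R\times C$, where $C$ is a group of binary sequences with the Hamming distance of weights $\lambda^i$. For $\lambda=2$, $C$ is the purely unrectifiable $1$-uniform space found by Bate~\cite{Bate}. In that case Claims~1 and~4 below, applied to $\R\times C$, give a space with the properties of his counterexample, for which we claim no novelty.

Two further steps are needed in non-integer dimension. First, balls of $\R\times C$ must be shown to be isodiametric for every $\lambda>1$, although no formula for their measure is available. Second, self-similarity only shows that this measure is a power of $r$ times a periodic function of $\log r$. The factor $\R^3$ is used to average the periodic function exactly, while keeping balls isodiametric.
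\end{Remark}

\begin{Remark}
If $\alpha$ is not an integer, then by~\cite{JuliaMerlo} the group $\G$ contains no set with unit density in dimension $\alpha$ for the smooth-box distance. Theorem~\ref{thm:main} shows that this rigidity is lost for an equivalent left-invariant distance that is homogeneous under a discrete group of dilations. We make no claim about distances that are homogeneous under all dilations.

For finite-dimensional norms we obtain an approximate version. With the notation of Claim~5, endow $\R^3\times\R\times\R^k$ with the norm $N(x,|s|+\sum_j|t_j|)$, and map $X$ into it by setting $t_j=\lambda^j\sum_iy_{ki+j}w^i$. Let $E$ be the image and $\theta=1-2/w$. Isolating the leading term gives $|\sum_i\varepsilon_iw^i|\ge\theta\sum_i|\varepsilon_i|w^i$ for $\varepsilon_i\in\{-1,0,1\}$, so the map changes distances by factors in $[\theta,1]$. Hence
\[
\theta^\alpha\le\frac{\Ha^\alpha(E\cap B(p,r))}{(2r)^\alpha}\le\theta^{-\alpha}\qquad\text{for all $p\in E$ and $r>0$,}
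\]
and $\theta\to1$ as $k\to\infty$ with $\alpha$ fixed. Thus no bound below $1$ for the lower density of sets of a given dimension $\alpha\ge6$ can hold uniformly over finite-dimensional normed spaces.
\end{Remark}

\begin{Remark}
The bound $\alpha\ge6$ is only used to obtain inequality~\eqref{eq:threshold} in the Appendix, which remains true for $\alpha\geq5.6$. We do not know which non-integer dimensions between $1$ and $5.6$ can occur.
\end{Remark}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set
\[
\gamma=\alpha-3\ge3,\qquad\lambda=2^{1/(\gamma-1)},\qquad\text{so that}\quad\lambda^\gamma=2\lambda.
\]
We use two auxiliary functions, both constructed in the Appendix. The first is a continuous $g:[0,1]\to[0,\infty)$ such that, for some $c>0$,
\begin{equation}\label{eq:g}
g=0\ \text{ on }[0,\lambda^{-2}],\qquad g(\rho)+g(\rho/\lambda)=c\ \text{ for }\rho\in[\lambda^{-1},1],
\end{equation}
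and such that
\begin{equation}\label{eq:sigma}
\sigma(\rho)=\Big(\int_\rho^1g(v)\,v^{-\gamma-1}\,dv\Big)^{1/3}\quad\text{is concave on }[0,1].
\end{equation}
Note that $\sigma$ is continuous and non-increasing, with $\sigma(0)>0=\sigma(1)$. The second function is $u$, which will be introduced in Claim~5.

\medskip

Let $C$ be the group of sequences $y\in\{0,1\}^\Z$ such that $y_i=0$ for all sufficiently large $i$, with coordinatewise addition modulo $2$, denoted by $\oplus$. Put
\[
|y|=\sum_{i\in\Z}y_i\lambda^i
\]
and endow $C$ with the invariant distance $|y\oplus z|$. The subgroups $C_n=\{y:y_i=0\text{ for }i\ge n\}$ are compact and open, and every bounded set is contained in one of them. Let $\nu$ be the Haar measure on $C$ with $\nu(C_n)=2^n$. We consider
\[
Y=\R\times C,\qquad d_Y((s,y),(s',y'))=|s-s'|+|y\oplus y'|,\qquad\mu_Y=\Le^1\times\nu .
\]
All balls of radius $r>0$ in $Y$ have the same measure
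\[
V(r)=2\int_C(r-|y|)_+\,d\nu(y),
\]
which is a positive and continuous function of $r$. The shift of indices that maps $C_n$ onto $C_{n+1}$ multiplies $|\cdot|$ by $\lambda$ and $\nu$ by $2$. Therefore
\begin{equation}\label{eq:scaling}
V(\lambda r)=2\lambda V(r)=\lambda^\gamma V(r).
\end{equation}

\medskip

{\bf Claim 1:} if $A\subset Y$ is compact and $\diam A\le2r$, then $\mu_Y(A)\le V(r)$.\\
Choose $n$ with $A\subset\R\times C_n$ and fix an integer $l<n$. Let $\Omega\subset C$ be the finite set of sequences supported in $I=\{l,\dots,n-1\}$. We identify its elements with subsets of $I$. We first show that every $f:\Omega\to\R$ such that
\begin{equation}\label{eq:admissible}
f(y)+f(z)\ge|y\oplus z|\qquad\text{for all }y,z\in\Omega
\end{equation}
satisfies
\begin{equation}\label{eq:discrete}
\sum_{y\in\Omega}(r-f(y))_+\le\sum_{y\in\Omega}(r-|y|)_+ .
\end{equation}

The first step is a compression in the style of Kleitman~\cite{Kleitman}. Fix $i\in I$ and, for $y\in\Omega$ with $i\notin y$, write $y^0=y$ and $y^1=y\cup\{i\}$. Define
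\[
\tilde f(y^0)=\min\{f(y^0),f(y^1)\},\qquad\tilde f(y^1)=\max\{f(y^0),f(y^1)\}.
\]
Then $\tilde f$ satisfies~\eqref{eq:admissible}. Indeed, let $i\notin y\cup z$. The four sums $f(y^\varepsilon)+f(z^{\varepsilon'})$ are all at least $|y\oplus z|$, which settles the pairs $(y^0,z^0)$ and $(y^1,z^1)$. If $\varepsilon$ is such that $\tilde f(y^0)=f(y^\varepsilon)$, then
\[
\tilde f(y^0)+\tilde f(z^1)\ge f(y^\varepsilon)+f(z^{1-\varepsilon})\ge|y\oplus z|+\lambda^i=|y^0\oplus z^1|,
\]
and the pair $(y^1,z^0)$ is symmetric.

Permuting the values of $f$ does not affect~\eqref{eq:discrete}. We may thus assume that $f$ maximizes $\sum_y|y|f(y)$ among its finitely many rearrangements that satisfy~\eqref{eq:admissible}. Passing from $f$ to $\tilde f$ strictly increases this sum unless $\tilde f=f$. Since $i$ is arbitrary, $f$ is non-decreasing with respect to inclusion. Hence $D=\{y\in\Omega:f(y)<r\}$ is closed under taking subsets, and we may assume that it is not empty.

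Next, there is a permutation $\pi$ of $D$ such that $y\cap\pi(y)=\emptyset$ for all $y\in D$. This is a classical fact, due to Erd\H os, Herzog and Sch\"onheim and, in a stronger form, to Berge (see~\cite{FranklKupavskii}). We recall a proof based on a well-known determinant (cf.~\cite{Lindstrom}). For $y,z\in D$ let
\[
M_{yz}=\sum_{v\subset y\cap z}(-1)^{\#v},
\]
which equals $1$ if $y\cap z=\emptyset$ and $0$ otherwise. All the sets $v$ in this sum belong to $D$. Thus $M=Z\Delta Z^{\top}$, where $Z$ and $\Delta$ are indexed by $D\times D$, the matrix $\Delta$ is diagonal with entries $(-1)^{\#v}$, and $Z_{yv}$ is $1$ if $v\subset y$ and $0$ otherwise. When $D$ is ordered by cardinality, $Z$ is triangular with unit diagonal. So $\det M=\pm1$, and any nonzero term in the expansion of $\det M$ provides $\pi$.

Since $|y\oplus\pi(y)|=|y|+|\pi(y)|$, summing~\eqref{eq:admissible} over the pairs $(y,\pi(y))$ gives $\sum_{y\in D}f(y)\ge\sum_{y\in D}|y|$. Therefore
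\[
\sum_{y\in\Omega}(r-f(y))_+=\sum_{y\in D}(r-f(y))\le\sum_{y\in D}(r-|y|)\le\sum_{y\in\Omega}(r-|y|)_+,
\]
which is~\eqref{eq:discrete}.

\medskip

We return to the set $A$. The cosets $y\oplus C_l$, $y\in\Omega$, form a partition of $C_n$. Consider the compact sets
\[
A_y=\{s\in\R:(s,z)\in A\text{ for some }z\in y\oplus C_l\}.
\]
If $A_y\ne\emptyset$, let $a_y=\min A_y$, $b_y=\max A_y$ and $f(y)=r-(b_y-a_y)/2\ge0$. Otherwise, let $f(y)=r+\sum_{i\in I}\lambda^i$. Points of $y\oplus C_l$ and $z\oplus C_l$ are at distance at least $|y\oplus z|$. So, when $A_y$ and $A_z$ are both nonempty,
\[
b_y-a_z+|y\oplus z|\le2r\qquad\text{and}\qquad b_z-a_y+|y\oplus z|\le2r .
\]
Adding these inequalities we get~\eqref{eq:admissible}, which is obvious if $A_y$ or $A_z$ is empty. Finally, every $z\in y\oplus C_l$ satisfies $|z|\le|y|+\lambda^l/(\lambda-1)$. By~\eqref{eq:discrete},
\[
\mu_Y(A)\le2^{l+1}\sum_{y\in\Omega}(r-f(y))_+\le2^{l+1}\sum_{y\in\Omega}(r-|y|)_+\le V\Big(r+\frac{\lambda^l}{\lambda-1}\Big).
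\]
The claim follows on letting $l\to-\infty$.

\medskip

We can now define $X$. Since $\sigma$ is concave and non-increasing, the set
\[
\{(x,\rho)\in\R^3\times\R:\ |\rho|\le1,\ |x|\le\sigma(|\rho|)\},
\]
where $|x|$ is the Euclidean norm, is the unit ball of a norm $N$ on $\R^3\times\R$. The function $N(x,\rho)$ is convex and even in $\rho$, hence non-decreasing in $\rho\ge0$. It follows that
\[
d((x,q),(x',q'))=N\big(x-x',d_Y(q,q')\big)
\]
is a distance on the Abelian group $X=\R^3\times Y$. It is translation invariant and comparable to $|x-x'|+d_Y(q,q')$, so $X$ is proper and its isometry group is transitive. Let $\mu=\Le^3\times\mu_Y$, let $W(r)$ be the $\mu$-measure of the balls of radius $r$, and set $\omega=4\pi/3$.

\medskip

{\bf Claim 2:} if $A\subset X$ is compact and $\diam A\le2r$, then $\mu(A)\le W(r)$.\\
For $q\in Y$ let $A^q=\{x\in\R^3:(x,q)\in A\}$, and define $R(q)\ge0$ by $\Le^3(A^q)=\omega R(q)^3$. As $A$ is compact, $R$ is upper semicontinuous with bounded support. Thus the sets $\{R\ge\eta\}$, $\eta>0$, are compact, and
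\begin{equation}\label{eq:layers}
\mu(A)=\int_0^\infty3\omega\eta^2\,\mu_Y(\{R\ge\eta\})\,d\eta .
\end{equation}
For $0<\eta\le r\sigma(0)$ put $\tau(\eta)=\max\{\rho\in[0,1]:r\sigma(\rho)\ge\eta\}$.

Let $\eta>0$ and $q,q'\in\{R\ge\eta\}$. By the Brunn--Minkowski inequality, the compact set $A^q-A^{q'}$ has volume at least $\omega(2\eta)^3$. Hence there are $x\in A^q$ and $x'\in A^{q'}$ with $|x-x'|\ge2\eta$. From $N(x-x',d_Y(q,q'))\le2r$ we obtain
\[
d_Y(q,q')\le2r\qquad\text{and}\qquad\eta\le r\,\sigma\Big(\frac{d_Y(q,q')}{2r}\Big).
\]
So $\{R\ge\eta\}$ is empty if $\eta>r\sigma(0)$, and has diameter at most $2r\tau(\eta)$ otherwise. By~\eqref{eq:layers} and Claim~1,
\[
\mu(A)\le\int_0^{r\sigma(0)}3\omega\eta^2\,V(r\tau(\eta))\,d\eta .
\]
When $A$ is the ball $B(0,r)$, we have $R(q)=r\sigma(d_Y(0,q)/r)$ for $d_Y(0,q)\le r$ and $R(q)=0$ elsewhere. In this case $\{R\ge\eta\}$ is a ball of radius $r\tau(\eta)$ in $Y$, so the last integral equals $W(r)$. This proves the claim.

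\medskip

{\bf Claim 3:} the ratio $W(r)/r^\alpha$ is a positive constant.\\
By~\eqref{eq:scaling} we can write $V(r)=r^\gamma P(r)$, where $P$ is positive and continuous and $P(\lambda r)=P(r)$. Using Fubini's Theorem, the definition of $\sigma$ and~\eqref{eq:g}, we compute
\begin{align*}
W(r)&=\omega r^3\int_{\{d_Y(0,q)\le r\}}\sigma\big(d_Y(0,q)/r\big)^3\,d\mu_Y(q)
=\omega r^3\int_0^1g(\rho)\rho^{-\gamma-1}V(r\rho)\,d\rho\\
&=\omega r^\alpha\int_{\lambda^{-2}}^1g(\rho)P(r\rho)\,\frac{d\rho}\rho
=\omega r^\alpha\int_{\lambda^{-1}}^1\big(g(\rho)+g(\rho/\lambda)\big)P(r\rho)\,\frac{d\rho}\rho\\
&=c\,\omega r^\alpha\int_{r/\lambda}^rP(\rho)\,\frac{d\rho}\rho .
\end{align*}
In the variable $\log\rho$, the last integral is taken over exactly one period of $P$. Hence it does not depend on $r$.

\medskip

We multiply $\mu$ by a constant in such a way that $\mu(B(p,r))=(2r)^\alpha$. Claim~2 then says that $\mu(A)\le(\diam A)^\alpha$ for every compact $A$. Since taking the closure does not change the diameter, (a) and (b) follow from the next, standard, claim.

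\medskip

{\bf Claim 4:} $\mu=\Ha^\alpha$ on Borel sets.\\
If a Borel set $E$ is covered by bounded sets $A_j$, then $\mu(E)\le\sum_j\mu(\overline{A_j})\le\sum_j(\diam A_j)^\alpha$. Thus $\mu\le\Ha^\alpha$.

Conversely, let $U$ be a bounded open set and $\delta>0$. The $5r$-covering lemma gives disjoint balls $B(p_j,r_j)\subset U$ with $10r_j\le\delta$ such that the balls $B(p_j,5r_j)$ cover $U$. As $\sum_j(10r_j)^\alpha\le5^\alpha\mu(U)$, we get $\Ha^\alpha(U)\le5^\alpha\mu(U)$. By the outer regularity of $\mu$, every $\mu$-null set is $\Ha^\alpha$-null. Since $\mu$ is doubling, Vitali's covering theorem~\cite[Theorem~1.6]{Heinonen} gives disjoint balls $B(p'_j,r'_j)\subset U$ with $2r'_j\le\delta$ that cover $U$ up to a $\mu$-null set. For these, $\sum_j(2r'_j)^\alpha=\mu(U)$. Therefore $\Ha^\alpha(U)\le\mu(U)$, and outer regularity gives $\Ha^\alpha\le\mu$.

\medskip

{\bf Claim 5:} $X$ is isometric to a closed subset of a group $(\G,d_\G)$ as in the statement.\\
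Fix an integer $k$ such that $w=\lambda^k\ge3$. In the Appendix we construct an even and subadditive function $u:\R\to[0,\infty)$ such that
\begin{equation}\label{eq:u1}
|t|^{1/2}\le u(t)\le2w^2|t|^{1/2},\qquad u(w^2t)=w\,u(t)\qquad\text{for all }t\in\R,
\end{equation}
and such that, whenever $\varepsilon_i\in\{-1,0,1\}$ and $\varepsilon_i=0$ for large $i$,
\begin{equation}\label{eq:u2}
u\Big(\sum_{i\in\Z}\varepsilon_iw^{2i}\Big)=\sum_{i\in\Z}|\varepsilon_i|w^i .
\end{equation}
Let $T$ span the center of the Lie algebra of $\HH$. Let $\|\cdot\|_c$ be the multiple of the Carnot--Carath\'eodory distance from the identity for which $\|\exp(tT)\|_c=2w^2|t|^{1/2}$. For $\xi\in\HH$ define
\[
\|\xi\|_u=\inf_{t\in\R}\big(u(t)+\|\xi\exp(-tT)\|_c\big).
\]
Since $T$ is central, the properties of $u$ give
\[
\|\xi^{-1}\|_u=\|\xi\|_u,\qquad\|\xi\xi'\|_u\le\|\xi\|_u+\|\xi'\|_u,\qquad\|\delta_w\xi\|_u=w\|\xi\|_u .
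\]
The choice $t=0$ shows that $\|\xi\|_u\le\|\xi\|_c$. The triangle inequality for $\|\cdot\|_c$ and the lower bound in~\eqref{eq:u1} show that $\|\xi\|_c\le2w^2\|\xi\|_u$. Moreover,
\[
u(t)+2w^2|t'-t|^{1/2}\ge u(t)+u(t'-t)\ge u(t'),
\]
with equality for $t=t'$, so that $\|\exp(t'T)\|_u=u(t')$.

Let $\G$ be the direct product of $k$ copies of $\HH$ and of $\R\times\R^3$. We set $d_\G(p,p')=\|p^{-1}p'\|$, where
\[
\|(\xi_0,\dots,\xi_{k-1},s,x)\|=N\Big(x,\ |s|+\sum_{j=0}^{k-1}\lambda^j\|\xi_j\|_u\Big).
\]
By the above, $d_\G$ is a left-invariant distance, it is bi-Lipschitz equivalent to the Carnot--Carath\'eodory one, and $\delta_w$ multiplies it by $w$. For $y\in C$ put $t_j(y)=\sum_iy_{ki+j}w^{2i}$. By~\eqref{eq:u2},
\[
\sum_{j=0}^{k-1}\lambda^ju\big(t_j(y)-t_j(z)\big)=\sum_{j=0}^{k-1}\sum_{i\in\Z}\lambda^{ki+j}|y_{ki+j}-z_{ki+j}|=|y\oplus z| .
\]
Hence the map
\[
X\ni(x,s,y)\longmapsto\big(\exp(t_0(y)T),\dots,\exp(t_{k-1}(y)T),s,x\big)\in\G
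\]
is an isometric embedding. Its image is closed because $X$ is complete, and the theorem is proved.
\end{proof}

\section*{Appendix}

It remains to construct the functions $g$ and $u$. We begin with $g$. The conditions~\eqref{eq:g} alone are easy to meet; the point is to reconcile them with the concavity required in~\eqref{eq:sigma}.

Put $a=1/\lambda$. Since $2^v\le1+v$ for $v\in[0,1]$ and $\gamma\ge3$, we have
\begin{equation}\label{eq:threshold}
(\gamma+1)\frac{1-a}a=(\gamma+1)(\lambda-1)\le2,
\end{equation}
because the middle term is at most $(\gamma+1)/(\gamma-1)$. Let $g_0(\rho)=3(1-\rho)^2\rho^{\gamma+1}$ and $c=g_0(a)$, and define
\[
g(\rho)=\begin{cases}
0&\text{if }\rho\in[0,a^2],\\
c-g_0(\lambda\rho)&\text{if }\rho\in[a^2,a],\\
g_0(\rho)&\text{if }\rho\in[a,1].
\end{cases}
\]

{\bf Claim 1:} $g$ is continuous and non-negative, and it satisfies~\eqref{eq:g} and~\eqref{eq:sigma}.

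Continuity and~\eqref{eq:g} are immediate. By~\eqref{eq:threshold}, the logarithmic derivative $\frac{\gamma+1}\rho-\frac2{1-\rho}$ of $g_0$ is non-positive on $[a,1)$. Thus $g_0\le c$ on $[a,1]$, and $g\ge0$.

Write $h(\rho)=g(\rho)\rho^{-\gamma-1}$ and $Q(\rho)=\int_\rho^1h$, so that $\sigma=Q^{1/3}$. The function $\sigma$ is of class $C^1$ on $[0,1)$, it is constant on $[0,a^2]$, and it equals $1-\rho$ on $[a,1]$. It is therefore enough to prove that it is concave on $[a^2,a]$. From now on we work on this interval, with one-sided derivatives at the endpoints. Here
\[
h(\rho)=c\rho^{-\gamma-1}-3\lambda^{\gamma+1}(1-\lambda\rho)^2
\]
and
\[
\sigma''=-\tfrac19Q^{-5/3}J,\qquad\text{where }J=3h'Q+2h^2 .
\]
We have $h'''<0$, so $h'$ is concave. Also $h'(a^2)\ge0$, because $h\ge0=h(a^2)$. We fix $\rho_0\in[a^2,a]$ and check that $J(\rho_0)\ge0$.

{\bf Case 1:} $h'(\rho_0)\ge0$. Both terms of $J(\rho_0)$ are non-negative.

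{\bf Case 2:} $h'(\rho_0)<0$. Since $h'$ is concave and $h'(a^2)\ge0$, both $h'$ and $h''$ are negative on $[\rho_0,a]$. There we have $J'=3h''Q+hh'\le0$, hence $J(\rho_0)\ge J(a)$. From
\[
h(a)=3(1-a)^2,\qquad Q(a)=(1-a)^3,\qquad h'(a)=-\frac{\gamma+1}a\,h(a)
\]
and~\eqref{eq:threshold} we conclude that
\[
J(a)=9(1-a)^4\Big(2-(\gamma+1)\frac{1-a}a\Big)\ge0 .
\]

\medskip

We now turn to $u$. Let $w\ge3$. An \emph{expansion} of $t\in\R$ is a sequence of integers $(m_i)_{i\in\Z}$, vanishing for large $i$, such that
\[
\sum_i|m_i|w^i<\infty\qquad\text{and}\qquad t=\sum_im_iw^{2i}.
\]
We call the first sum the \emph{cost} of the expansion, and we define $u(t)$ as the infimum of the costs of the expansions of $t$.

\medskip

{\bf Claim 2:} $u$ is even and subadditive, and it satisfies~\eqref{eq:u1}.

Expansions can be negated, added and shifted by one index. This shows that $u$ is even and subadditive, and that $u(w^2t)=w\,u(t)$. Since the $m_i$ are integers, every expansion of $t$ satisfies
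\[
\sum_i|m_i|w^i\ge\sum_i|m_iw^{2i}|^{1/2}\ge|t|^{1/2}.
\]
Clearly $u(0)=0$. If $w^{2n}\le t<w^{2n+2}$, the greedy expansion of $t$ in base $w^2$ has digits $0\le m_i\le w^2$, which vanish for $i>n$. Its cost is at most $w^2\cdot w^{n+1}/(w-1)\le2w^2t^{1/2}$.

\medskip

{\bf Claim 3:} $u$ satisfies~\eqref{eq:u2}.

The sequence $(\varepsilon_i)$ is itself an expansion of $t=\sum_i\varepsilon_iw^{2i}$, and we must show that no other expansion $(m_i)$ is cheaper. Let $e_i=m_i-\varepsilon_i$ and let $n$ be the largest index with $e_n\ne0$. As $\sum_ie_iw^{2i}=0$,
\[
w^{2n}\le\sum_{i<n}|e_i|w^{2i}\le w^{n-1}\sum_{i<n}|e_i|w^i,
\]
so that $\sum_{i\le n}|e_i|w^i\ge w^{n+1}$. Using $|m_i|-|\varepsilon_i|\ge|e_i|-2$ and $w\ge3$, we obtain
\[
\sum_i|m_i|w^i-\sum_i|\varepsilon_i|w^i\ge\sum_{i\le n}(|e_i|-2)w^i\ge w^{n+1}-\frac{2w^{n+1}}{w-1}\ge0,
\]
as required.

\end{document}
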